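\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\ep}{\epsilon}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\kl}{\mathrm{KL}}
\newcommand{\gb}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}
\title[Thermodynamics of localized polymers]{Specific heat and entropy
fluctuations of localized directed polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study directed polymers with Gaussian steps in a Gaussian environment, in
every dimension and at every temperature in the localized phase. We prove that
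the free energy is twice continuously differentiable, that the specific heat is
self-averaging, and that the energy obeys a quenched central limit theorem.
Under a spectral condition on the environment, we also prove the prediction of
Fisher and Huse that the internal energy and the entropy have sample-to-sample
fluctuations of order $\sqrt n$.
\end{abstract}

\maketitle

\section{Introduction and main results}
A directed polymer at low temperature is pinned by its environment to a
favorite path. For physicists, this fact is the first step in a theory of the
pinned phase, the droplet theory of Fisher and Huse \cite{fh91}, which goes on
to describe how the energy and the entropy fluctuate. Path localization now has
rigorous proofs, among them that of Chatterjee \cite{chatterjee19}. The
thermodynamics of the localized polymer is much less understood, and it is the
subject of this article. We first introduce the quantities involved.

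\subsection{Thermal and sample-to-sample fluctuations}
Let $H_n$ be a random function on a probability space of configurations, and
let $\mu$ be the Gibbs measure with density $e^{\beta H_n}/Z_n$. Write
$\gb{\cdot}$ for the average over one or more independent samples from $\mu$,
which are called replicas. The symbols $\pp$, $\ee$ and $\var$ refer to the
disorder. Up to signs and powers of $\beta$, the free energy, internal energy,
entropy and specific heat are
\[
p_n(\beta):=\frac{\ee\log Z_n}{n},\quad U_n:=\gb{H_n},\quad
S_n:=\log Z_n-\beta U_n,\quad v_n:=\frac{\gb{(H_n-U_n)^2}}{n}.
\]

The energy fluctuates for two reasons. Its thermal fluctuations, in a fixed
environment, are measured by $v_n$. Since $\ee v_n=p_n''$, they govern the
regularity of $p=\lim p_n$. A jump of $p'$ is a first order phase transition,
and a jump or divergence of $p''$ is a second order transition. The
sample-to-sample fluctuations are those of the random variable $U_n$.

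According to \cite{fh91}, the whole pinned phase is controlled by one
zero-temperature fixed point, so no further transition is expected inside it.
The same theory predicts that $U_n$ and $S_n$ fluctuate on the scale $\sqrt n$,
and that these fluctuations almost cancel in $\log Z_n=\beta U_n+S_n$. This
prediction is the basis of the droplet explanation of temperature chaos. It has
been tested numerically in \cite{whs00,mg06}.

\subsection{Directed polymers in a Gaussian environment}
Fix $d\ge1$ and a positive definite function $R$ on $\rr^d$ that is real,
H\"older continuous and compactly supported, with $R(0)=1$. Let
$\omega_1,\omega_2,\ldots$ be independent, continuous, centered Gaussian fields
on $\rr^d$ with covariance $R(x-y)$. Let $\kappa$ be the standard Gaussian
density on $\rr^d$. For a path $\gamma=(\gamma_1,\ldots,\gamma_n)$ with
$\gamma_0=0$, put
\[
H_n(\gamma):=\sum_{k=1}^n\omega_k(\gamma_k),\qquad
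\mu(d\gamma):=\frac{e^{\beta H_n(\gamma)}}{Z_n}
\prod_{k=1}^n\kappa(\gamma_k-\gamma_{k-1})\,d\gamma_k.
\]
This is a continuous-space form of the model of Huse and Henley \cite{hh85}.
See \cite{mejane04,bl19} for polymers with Gaussian steps and \cite{comets17}
for general background.

By Jensen's inequality $np_n$ is superadditive, so $p=\lim p_n=\sup p_n$
exists. Gaussian integration by parts gives
\begin{equation}\label{ibp}
p_n'=\beta(1-q_n),\qquad
q_n:=\frac1n\sum_{k=1}^n\ee\gb{R(\gamma_k-\gamma_k')}\ge0,
\end{equation}
where $\gamma,\gamma'$ are replicas. Thus $\beta^2/2-p$ is nondecreasing. Let
\[
\beta_c:=\sup\{\beta\ge0:p(\beta)=\beta^2/2\}.
\]
This number is finite (see the remark after Lemma \ref{cubelmm}), and
$(\beta_c,\infty)$ is the localized phase. The following preliminary fact is
proved in Section \ref{proofsec}.

\begin{prop}\label{qprop}
We have $0\le p_n''\le 1-q_n$. Consequently, $q_n$ converges locally uniformly
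on $(0,\infty)$ to the continuous function $q=1-p'/\beta$, which is positive on
$(\beta_c,\infty)$.
\end{prop}

Most rigorous work on the localized phase concerns the overlap on the lattice.
Chatterjee \cite{chatterjee19} showed that the quenched overlap is bounded away
from zero in probability at low temperature. This was developed in
\cite{bc20,bates21} and extended to the whole localized phase by Li, Sun, Wei
and Zhang \cite{lswz}. Comets \cite[Conjecture 6.1]{comets17} conjectured that
the free energy of the Gaussian lattice model is differentiable in this phase,
with derivative less than the annealed one. The strict inequality is proved in
\cite{lswz}. Lacoin \cite{lacoin25} showed that for $d\ge3$ the gap between the
quenched and annealed free energies vanishes to infinite order at $\beta_c$. A
form of temperature chaos for the solvable continuum polymer in $d=1$ was
obtained in \cite{ggh}. I am not aware of earlier results on the convergence of
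the specific heat, or on the size of the entropy fluctuations, for a localized
non-solvable polymer on $\zz^d$ or $\rr^d$.

For disordered pinning models, smoothness of the free energy and a quenched
central limit theorem are known in the localized phase \cite{gt06,glz}. Those
proofs rest on exponential decay of correlations. Here the averaged
correlations are expected to decay only as a power, because of rare, nearly
degenerate detours \cite{hf94}. A detour of length $\ell$ should change the
energy by about $\sqrt\ell$, so all scales can contribute to $v_n$.

\subsection{Results}
The first theorem describes the thermal fluctuations. In particular, it shows
that the localized phase contains no transition of first or second order.

\begin{thm}\label{mainthm}
In every dimension, $p$ is twice continuously differentiable on
$(\beta_c,\infty)$, and $p''>0$ there. Moreover:
\begin{enumerate}[\textup{(}i\textup{)}]
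\item $\ee|v_n-p''(\beta)|\to0$, uniformly on compact subsets of
$(\beta_c,\infty)$.
\item For every $\beta>\beta_c$, with $\mathcal N$ the standard normal
distribution function,
\[
\sup_{t\in\rr}\Bigl|\mu\Bigl(H_n-U_n\le t\sqrt{np''(\beta)}\Bigr)
-\mathcal N(t)\Bigr|\to0\quad\text{in probability.}
\]
\end{enumerate}
\end{thm}

It follows that the order parameter $q$ is continuously differentiable in the
localized phase. The second theorem identifies the order of the
sample-to-sample fluctuations. For it we assume that, for some $c>0$ and some
integer $J$, the Fourier transform of $R$ satisfies
\begin{equation}\label{spec}
\widehat R(\xi)\ge c(1+|\xi|)^{-2J}\quad\text{for all }\xi\in\rr^d.
\end{equation}
For example, if $R_0$ is any covariance of the kind allowed above, then
$e^{-|x|}R_0(x)$ satisfies \eqref{spec}.

\begin{thm}\label{entthm}
Assume \eqref{spec}. In every dimension and for every $\beta>\beta_c$, there is
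a constant $c>0$ such that for all large $n$,
\[
cn\le\ee(\var(U_n\mid Z_n))\le\var(U_n)\le n
\qquad\text{and}\qquad c\beta^2n\le\var(S_n)\le4\beta^2n.
\]
\end{thm}

So the fluctuations of order $\sqrt n$ remain even when the free energy of the
sample is known exactly. They are a feature of the localized phase: Lemma
\ref{lclmm} gives $\var(U_n)/n\le1-p_n''$, and the integral of the right side
over $[0,\beta_c]$ tends to zero.

\subsection{Scope and a conjecture}
The proofs use the Gaussian form of the steps, and do not cover the
nearest-neighbor walk. They also leave open the continuity of $p''$ at the
single point $\beta_c$. Finally, Theorem \ref{entthm} gives no limit law. The
droplet picture suggests the following.

\begin{conj}
For $\beta>\beta_c$, $(U_n-\ee U_n)/\sqrt n$ converges in law to a
nondegenerate Gaussian random variable.
\end{conj}

\section{Proofs}\label{proofsec}
Let $\nu=\ee\gb{\cdot}$ denote the joint law of the environment and the
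replicas, as well as the corresponding expectation. Put
\[
V_k(x):=\omega_k(\gamma_k+x),\quad u_k:=\gamma_k-\gamma_{k-1},\quad
\eta_k:=\gamma_k'-\gamma_k,\quad \delta_n:=n(p-p_n)\ge0.
\]
Thus $V$ is the environment seen from the path. Constants $c,C$ may depend on
$d,R,\beta$ and on parameters that have been fixed, but not on $n$.

Let $\qq$ be the law under which $\gamma$ is a Gaussian random walk independent
of $\omega$. Under $\qq$, the sequence $V$ has law $\pp$ and is independent of
$u$. By \eqref{ibp}, the relative entropy $\kl(\nu|\qq)=n(\beta p_n'-p_n)$ is
at most $\beta^2n$. Hence, for any function $\Psi$ of $(\omega,\gamma)$,
\begin{equation}\label{ent}
\nu(\Psi)\le\beta^2n+\log\qq(e^\Psi).
\end{equation}
In particular,
\begin{equation}\label{kin}
\sum_{k=1}^n\nu\bigl(|u_k|^2+V_k(0)^2\bigr)\le Cn.
\end{equation}
We will also use the Gaussian concentration bound
\begin{equation}\label{conc}
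\ee Z_n^s\le\exp(snp_n+s^2\beta^2n/2),\qquad s\in\rr,
\end{equation}
and its analogue for point-to-point partition functions.

Our first tool is the following standard fact. Suppose that a probability
measure has a log-concave density with respect to a Gaussian measure. Let $F$
be a function of finitely many linear functionals, which is $\ell$-Lipschitz in
coordinates that are standard normal under the Gaussian measure. Then, under
the first measure,
\begin{equation}\label{herbst}
E(e^{F-E(F)})\le e^{\ell^2/2}.
\end{equation}
In finite dimensions this follows from \cite{bl00}. The general case reduces to
that one, because integration against Lebesgue or Gaussian measure preserves
log-concavity \cite{prekopa73,borell74}.

For spin glasses, log-concavity of the disorder given one or two replicas has
been used to prove concavity of the free energy in $\beta^2$; see
\cite{almp,chi} and the references there. The next lemma is a version of that
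idea for polymers, with shears in place of gauge transformations. For
$A\subseteq\{1,\ldots,n\}$ let
\[
\Delta(A):=\sum_{k\in A}\bigl(\omega_k(\gamma_k)-\omega_k(\gamma_k')\bigr).
\]

\begin{lmm}\label{lclmm}
Let $A\subseteq\{1,\ldots,n\}$, $t\in\rr$ and $0<m\le1$.
\begin{enumerate}[\textup{(}a\textup{)}]
\item If $F=\sum_{k\in A}V_k(0)$, then $\nu(e^{t(F-\nu(F))})\le e^{t^2|A|/2}$.
\item $\nu(e^{t\Delta(A)}\mid\eta)\le
\exp\bigl(t^2\sum_{k\in A}(1-R(\eta_k))\bigr)\le e^{2t^2|A|}$.
\item Let $d\nu^m:=Z_n^m\,d\nu/\ee Z_n^m$. Under $\nu^m$, the pair $(V,u)$ has
a log-concave density with respect to the product of $\pp$ and the centered
Gaussian measure with covariance $m^{-1}I$.
\end{enumerate}
\end{lmm}
\begin{proof}
Write a general path as $\gamma+z$, and let $\nabla z_k=z_k-z_{k-1}$. Then
$Z_n=e^{-|u|^2/2+G(V,u)}$, where
\[
G(V,u):=\log\int\exp\Bigl(\beta\sum_kV_k(z_k)-u\cdot\nabla z\Bigr)
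\prod_k\kappa(\nabla z_k)\,dz
\]
is jointly convex. For $0\le m\le1$, the density of $\nu^m$ with respect to
$\pp(dV)\,du$ is proportional to
\[
\exp\Bigl(\beta\sum_kV_k(0)-\frac m2|u|^2-(1-m)G(V,u)\Bigr).
\]
This proves (c). For (a), take $m=0$, integrate out $u$ and use \eqref{herbst}.

In the same way, the density of $(V,u)$ given $\eta$ is proportional to
\[
\exp\Bigl(\beta\sum_k(V_k(0)+V_k(\eta_k))-u\cdot\nabla\eta-2G(V,u)\Bigr),
\]
which is log-concave. Given $\eta$, the variable $\Delta(A)$ is a linear
functional of $V$ whose variance under $\pp$ is $2\sum_{k\in A}(1-R(\eta_k))$.
The map $(\omega,\gamma,\gamma')\mapsto(\omega(-\,\cdot),-\gamma',-\gamma)$
preserves $\nu$, fixes $\eta$ and reverses the sign of $\Delta(A)$. Therefore
$\nu(\Delta(A)\mid\eta)=0$, and (b) follows from \eqref{herbst}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{qprop}]
Since $2np_n''=\nu(\Delta(\{1,\ldots,n\})^2)$, part (b) gives
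$p_n''\le1-q_n$. So the functions $p_n'$ are uniformly Lipschitz, and converge
locally uniformly to $p'$. By \eqref{ibp} the same inequality says that $q_n$
is nondecreasing, and hence so is $q$. If $\beta>\beta_c$, then
$\int_0^\beta sq(s)\,ds=\beta^2/2-p(\beta)>0$, so $q(\beta)>0$.
\end{proof}

We next prove a law of large numbers along the path. A \emph{local observable}
is a measurable function $\phi$ of $(V_j,u_j)_{1\le j\le r}$, for some $r$. It
may depend on $\beta$, continuously in $\qq$-probability. Let $\phi_k$ be its
value at $(V_{k+j},u_{k+j})_{1\le j\le r}$. In all sums over $k$, we omit the
terms that would involve times outside $\{1,\ldots,n\}$.

\begin{lmm}\label{llnlmm}
For each bounded local observable $\phi$, there is a continuous function
$\bar\phi(\beta)$ such that for every compact set $K$,
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\sup_{\beta\in K}\frac1n\sum_k
\nu\biggl|\frac1L\sum_{j=k+1}^{k+L}\phi_j-\bar\phi\biggr|=0.
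\]
In particular, $n^{-1}\sum_k\phi_k\to\bar\phi$ in $L^1(\nu)$, uniformly on $K$.
If $\phi>0$ almost surely under $\qq$, then $\bar\phi>0$.
\end{lmm}
\begin{proof}
Suppose first that $\phi$ does not depend on $\beta$, and is a Lipschitz
function of $u$ and finitely many values of $V$. Divide time into consecutive
windows of length $L$, starting from any offset less than $L$. Let $\Phi_b$ be
the sum of those $\phi_j$ that depend only on the $b$th window. For signs
$s_b=\pm1$, the function $\Phi^s:=\sum_bs_b\Phi_b$ is bounded by $Cn$ and is
$C\sqrt n$-Lipschitz, with $C$ independent of $L$.

Let $A$ be the event $|\Phi^s-\nu^m(\Phi^s)|>\ep n$. Lemma \ref{lclmm}(c) and
\eqref{herbst} give $\nu^m(A)\le2e^{-cm\ep^2n}$. By the Cauchy--Schwarz
inequality and \eqref{conc},
\[
\nu(A)^2\le\nu^m(A)\,\ee Z_n^m\,\ee Z_n^{-m}\le2e^{(m^2\beta^2-cm\ep^2)n}.
\]
Take $m$ to be a small multiple of $\ep^2$. It follows that for large $n$,
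\begin{equation}\label{expconc}
\nu(|\Phi^s-\nu(\Phi^s)|>2\ep n)\le2e^{-c\ep^4n}.
\end{equation}
If $L$ is large, a union bound over the at most $2^{n/L}$ choices of signs
shows that $\sum_b\nu|\Phi_b-\nu(\Phi_b)|\le3\ep n$ for large $n$.

To identify the means, let $b_L$ be the $\nu$-mean of $\sum_j\phi_j$ for the
polymer of length $L$. For a small $\lambda=\lambda(\ep)>0$,
\begin{align*}
\lambda\nu(\Phi^s)+2\lambda\ep n+\log3&\ge\log\nu(e^{\lambda\Phi^s})
\ge\ee\log\gb{e^{\lambda\Phi^s}}\\
&\ge\sum_b(Lp_L+\lambda s_bb_L)-np.
\end{align*}
The first inequality comes from \eqref{expconc}. The last one uses
superadditivity over the windows for the Hamiltonian $\beta H_n+\lambda\Phi^s$,
and then Jensen's inequality in each window. Choose $s_b$ to be the sign of
$b_L-\nu(\Phi_b)$. Since $p_L\to p$ uniformly on $K$, we get
$\sum_b|\nu(\Phi_b)-b_L|\le3\ep n$ when first $L$ and then $n$ is large. This
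shows that the continuous functions $b_L/L$ form a uniformly Cauchy sequence.
Call the limit $\bar\phi$. Averaging over the offset proves the claim for such
$\phi$.

If $\psi\ge0$ is a local observable of range $r$, then \eqref{ent}, applied to
each residue class modulo $r$, gives
\begin{equation}\label{ac}
\frac1n\sum_k\nu(\psi_k)\le\frac{\beta^2r+\log\qq(e^{\lambda\psi})}{\lambda}
\quad\text{for all }\lambda>0.
\end{equation}
So a bounded change of $\phi$ that is small in $L^1(\qq)$ has a uniformly small
effect. The general case follows by approximation and the compactness of $K$.
For the last assertion, apply \eqref{ac} to $\psi=1_{\{\phi<\ep\}}$.
\end{proof}

Here is the plan for the rest of the argument. We first show that two replicas
have overlap close to $q$ in most time windows of a large fixed length. This
takes three steps: upper deviations of $\log Z_n$ are arbitrarily cheap per
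unit of gain (Lemma \ref{peaklmm}); hence the polymer cannot have many nearly
optimal positions, or it would profit from such deviations (Lemma
\ref{tightlmm}); hence distant boundary conditions are forgotten (Lemma
\ref{purelmm}). When the replicas come close, they can be exchanged. This
splits their energy difference into pieces with independent signs, and Lemma
\ref{lclmm}(b) controls the long pieces without any rate of mixing. That gives
Theorem \ref{mainthm}. For Theorem \ref{entthm}, we construct local changes of
the environment that preserve $Z_n$ exactly but alter $U_n$.

Until Lemma \ref{meetlmm}, $\beta$ is fixed. Let $Z_{s,t}(x,y)$ be the
partition function, as a density in $y$, of paths from $x$ at time $s$ to $y$
at time $t$. It involves $\omega_{s+1},\ldots,\omega_t$. Put
\[
W_{s,t}:=e^{-(t-s)p}Z_{s,t},\qquad W_t(A):=\int_AW_{0,t}(0,y)\,dy,\qquad
W_t:=W_t(\rr^d).
\]
The letter $B$ will denote a cube $z+[0,1]^d$ with $z\in\zz^d$, and
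$B_0=[0,1]^d$. If $h$ is the convolution of $\kappa$ with a positive measure,
then $\log h(x)+|x|^2/2$ is convex. Consequently,
\begin{equation}\label{semi}
h(x+z)\ge h(x)e^{z\cdot\nabla\log h(x)-|z|^2/2},\qquad
\sup_Bh\le e^{d/8}\sum_{v\text{ corner of }B}h(v).
\end{equation}
The following lemma is a fractional moment argument in the manner of
\cite{cv06}.

\begin{lmm}\label{cubelmm}
There is a constant $c_d>0$, depending only on $d$, such that
$\sum_B\ee W_t(B)^m\ge c_d$ for all $t\ge1$ and $0<m\le1$. Moreover, for
$t\ge2$ and $|x-y|_\infty\le1$,
\[
\delta_t+\ee|\log W_{0,t}(x,y)|\le C\sqrt t\log t.
\]
\end{lmm}
\begin{proof}
Denote the sum by $\sigma_t$; it is finite by Jensen's inequality. Decompose
according to the cube visited at time $s$, and use the second bound in
\eqref{semi}. This gives $\sigma_{s+t}\le C_d\sigma_s\sigma_t$. On the other
hand, $\sigma_t\ge\ee W_t^m\ge e^{-m\delta_t}$ does not decay exponentially.
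Hence $C_d\sigma_t\ge1$ for all $t$.

Let $W^\circ(y):=e^{-\beta\omega_t(y)}W_{0,t}(0,y)$. This function is
independent of $\omega_t$ and satisfies \eqref{semi}. Shearing the environment
shows that $W^\circ(y)$ has the law of $e^{-|y|^2/2t}W^\circ(0)$. Therefore
\[
c_d\le C\sum_{v\in\zz^d}\ee W^\circ(v)^m\le
C(t/m)^{d/2}\exp\bigl(m\,\ee\log W^\circ(0)+m^2\beta^2t/2\bigr).
\]
Taking $m=t^{-1/2}$ yields $\ee\log W_{0,t}(0,0)\ge-C\sqrt t\log t$. Jensen's
inequality on $B_0$ gives $0\ge-\delta_t\ge\ee\log W_{0,t}(0,0)-C$. The second
claim now follows from shear invariance and Gaussian concentration.
\end{proof}

With $t=1$ and $m=1/\beta$, the first claim gives
$c_d\le Ce^{-p/\beta}\beta^{d/2}$ for $\beta\ge1$, with $C$ independent of
$\beta$. So $p=O(\beta\log\beta)$ and $\beta_c<\infty$. From now on
$\beta>\beta_c$.

The second half of the next proof exploits the many times and places at which a
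rare event can begin. This idea comes from work of Junk \cite{junk} and of Junk
and Lacoin \cite{jl24} on the weak disorder phase.

\begin{lmm}\label{peaklmm}
For each $m\in(0,1]$ there are $a,c,C>0$ and an integer $T_0$ with the
following property. For every $j\ge1$, with $T_j:=jT_0+1$, there is an event
$E_j$ of probability $e^{-maj}/2$, determined by
$\{\omega_k(x):k\le T_j,\ |x|\le C\}$, on which
\[
W_{0,T_j}(x,y)\ge ce^{aj}\quad\text{for all }x\in B_0,\ y\in[-1,2]^d.
\]
\end{lmm}
\begin{proof}
Let $\mathcal M$ be the set of $m\in(0,1]$ such that $\ee W_t^m>1$ for some
$t$. It is relatively open and upward closed, and it contains $1$ because
$\beta>\beta_c$. So $\mathcal M=(m_*,1]$ with $m_*<1$. By the concavity of
$x\mapsto x^m$,
\begin{equation}\label{supermult}
\ee(W_{s+t}^m\mid\omega_1,\ldots,\omega_s)\ge W_s^m\,\ee W_t^m.
\end{equation}

We first construct the events for $m\in\mathcal M$. By \eqref{supermult},
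$\ee W_t^m\ge e^{ct}$ for arbitrarily large $t$. The paths that travel farther
than $t^2$ contribute at most $e^{Ct-ct^3}$ to $\ee W_t$, and can be discarded.
For a cube $B$, let $\zeta$ be the infimum over $x\in B_0$ of the $W$-weight of
the paths of length $t+1$ from $x$ that first step into $B_0$, then stay within
distance $t^2$ of $\gamma_1$, and end in $B$. The density of the first step is
bounded below, and there are $O(t^{2d})$ relevant cubes. By concavity again, we
can choose $t$ large and $B$ so that $\ee\zeta^m\ge e^{ct/2}$. Also
$\ee\zeta^2\le e^{Ct}$. There must then be some $a'\ge1$ with
$\pp(\zeta\ge e^{a'})\ge e^{-ma'}$, since otherwise integrating the tail would
give $\ee\zeta^m\le Ct$.

Follow this event by a translate of its mirror image, which leads back from $B$
to $B_0$. Repeat the round trip $j$ times. Finally require that
$\omega_{T_j}\ge-C$ on $[-1,2]^d$, which has probability at least $1/2$. A
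subset of the resulting event is as required, with $a=2a'$ and $T_0=2t+2$.

It remains to show that $m_*=0$. Suppose not. Let $\tau$ be the first time that
$W_t\ge y$. For $z<1$ the series $\Sigma:=\sum_{t\ge0}z^t\ee W_t^{m_*}$ is
finite, and \eqref{supermult} gives
$\Sigma\ge\ee(z^\tau W_\tau^{m_*};\tau<\infty)\Sigma$. Hence
$\pp(\sup_tW_t\ge y)\le y^{-m_*}$, and so
\begin{equation}\label{maxbd}
\ee\sup_tW_t^m<\infty\quad\text{for }0<m<m_*.
\end{equation}
Choose $m<m_*<m'\le1$ with $m'-m<m'/(2d+2)$. Take the events $E_j$ for $m'$,
and let $\pi:=\pp(E_j)$ and $\ell:=\pi^{-1/(2d+2)}$. Consider the pairs $(t,B)$
with $\ell/2\le t\le\ell$ and $B$ within distance $\ell^2$ of the origin. For
large $j$ there are at most $1/\pi$ of them. Attach to each pair the translate
of $E_j$ that starts there. Split the pairs into $Cj$ classes, according to $t$
modulo $T_j$ and the position of $B$ modulo a large constant, so that the
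events in one class are independent. The cubes beyond distance $\ell^2$
contribute negligibly in Lemma \ref{cubelmm}, so some class satisfies
$\sum\ee W_t(B)^m\ge c\ell/j$.

Fix $y>0$. Call a pair in this class active if $W_t(B)\ge y$, and let $N_y$ be
the number of active pairs. Let $A_y$ be the event that the translate of $E_j$
occurs for some active pair. Examine the active pairs in order of time,
stopping at the first success. Each trial succeeds with conditional probability
$\pi$. Therefore
\[
\pp(A_y)\ge\pi\,\ee(N_y;A_y^c)\ge\pi\,\ee N_y-\pp(A_y).
\]
On $A_y$ we have $\sup_tW_t\ge cye^{aj}$. Integrating against $my^{m-1}dy$ gives
\[
\ee\sup_tW_t^m\ge ce^{maj}\pi\ell/j\ge
\frac cj\exp\Bigl(aj\Bigl(m-m'+\frac{m'}{2d+2}\Bigr)\Bigr).
\]
This tends to infinity with $j$, contradicting \eqref{maxbd}.
\end{proof}

For the polymer of length $n$, define
\[
\Sigma_\theta(n,k):=\sum_B\mu(\gamma_k\in B)^\theta.
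\]

\begin{lmm}\label{tightlmm}
For every $\theta\in(0,1)$,
\[
\lim_{K\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n=N+1}^{2N}
\max_{k\le n}\pp(\Sigma_\theta(n,k)>K)=0.
\]
\end{lmm}
\begin{proof}
Let $w_B:=\mu(\gamma_k\in B)$, and let $g_k(x):=\int Z_{k,n}(x,y)\,dy$, with
$g_n=1$. Insert $T$ new independent fields after time $k$, and let $W'$ be the
corresponding copy of $W_{0,T}$. This multiplies $Z_n$ by $e^{Tp}X$, where
\[
X=\int\mu(\gamma_k\in dx)\int W'(x,y)\frac{g_k(y)}{g_k(x)}\,dy.
\]
The result has the law of $Z_{n+T}$, so $\ee\log X=\delta_n-\delta_{n+T}$. By
\eqref{semi} and Jensen's inequality, the logarithm of the inner integral is at
least the average of $\log W'(x,y)$ over $y\in x+[-1,1]^d$, minus a constant.
Thus $\ee(\log X)^-\le C\sqrt T\log T$ by Lemma \ref{cubelmm}.

For large $s$, let $A_s$ be the event that at least $e^{\theta s/4}$ cubes have
$w_B\ge e^{-s}$. Apply Lemma \ref{peaklmm} with $m=\theta/16$ and
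$j=\lceil2s/a\rceil$, and take $T=T_j\le Cs$. Given the old environment in
$A_s$, these cubes provide at least $ce^{\theta s/4}$ independent translates of
$E_j$ in the new fields, each of probability at least $ce^{-\theta s/8}$. So
one of them occurs with probability at least $1/2$, and then $\log X\ge s-C$.
It follows that
\[
\frac s4\,\pp(A_s)\le\ee(\log X)^+\le\delta_n-\delta_{n+T}+C\sqrt s\log s.
\]
The sum of $\delta_n-\delta_{n+T}$ over $N<n\le2N$ is at most
$CT\sqrt N\log N$, by telescoping and Lemma \ref{cubelmm}. Therefore
\[
\frac1N\sum_{n=N+1}^{2N}\max_k\pp(A_s)\le
\frac{C\log s}{\sqrt s}+\frac{C\log N}{\sqrt N}.
\]
Sum this over the powers of two in $[s_0,N]$. The total is small when $s_0$ and
then $N$ are large. If none of these events $A_s$ occurs, the cubes with
$w_B\ge e^{-N/2}$ contribute at most $C(s_0)$ to $\Sigma_\theta$. The other
cubes within distance $N^2$ of the origin contribute at most
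$CN^{2d}e^{-\theta N/2}$. The expected contribution of the remaining cubes
tends to zero, because $\ee w_B\le e^{CN}\qq(\gamma_k\in B)^{1/2}$ by the
Cauchy--Schwarz inequality and \eqref{conc}.
\end{proof}

Let $\ch$ be the Cameron--Martin space of $\omega_1$, and let
$e_x:=R(\cdot-x)\in\ch$, so that $(e_x,e_y)=R(x-y)$. Define
\[
M_k^r:=\gb{e_{\gamma_k}\mid\gamma_{k-r},\gamma_{k+r}},\qquad
\alpha_k^r:=|M_k^r|^2\le1.
\]
Up to a shift of the index, $\alpha^r$ is a local observable. Since $\gamma$ is
a Markov chain under $\mu$, the sequence $(M_k^r)_r$ is a reverse martingale.
So $\bar\alpha^r$ decreases to a limit $q_*\ge q$.

The next proof integrates by parts in a measure that favors unlikely paths. A
related reweighting appears in \cite{lswz}.

\begin{lmm}\label{purelmm}
We have $q_*=q$.
\end{lmm}
\begin{proof}
Fix $\theta\in(0,1)$. Choose $n$ uniformly from $(N,2N]$ and $k$ uniformly from
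$[1,n-L]$, and let $I=(k,k+L]$. In this proof, probabilities and expectations
include these two choices, and limits are taken as $N\to\infty$ and then
$L\to\infty$. Put
\[
M_j:=\gb{e_{\gamma_j}\mid\gamma_k,\gamma_{k+L}},\qquad
A:=\frac1L\sum_{j\in I}|M_j|^2,\qquad\xi:=\frac1L\sum_{j\in I}V_j(0).
\]
If $k+r\le j\le k+L-r$, the Markov property gives
$\nu|M_j^r-M_j|^2\le\nu(\alpha_j^r)-\nu(\alpha_j^L)$. Lemma \ref{llnlmm}, used
for large $r$, therefore shows that $A\to q_*$ in $\nu$-probability. The same
lemma, with a truncation justified by \eqref{kin}, shows that
$\xi\to\beta(1-q)$; the limit is identified by \eqref{ibp}.

Let $h$ be the density of $(\gamma_k,\gamma_{k+L})$ under $\mu$, viewed as a
function of the path, and let
\[
d\tilde\mu:=\frac{h^{\theta-1}}{\gb{h^{\theta-1}}}\,d\mu.
\]
We claim that the two limits also hold under $\ee\tilde\mu$. By Jensen's
inequality on each product of two cubes,
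\[
\gb{h^{\theta/2-1}}=\int h^{\theta/2}\le
\Sigma_{\theta/4}(n,k)\,\Sigma_{\theta/4}(n,k+L),
\]
which is tight by Lemma \ref{tightlmm}. Next, let $K_j\ge0$ be the conditional
relative entropy of the $j$th step under $\mu$, given the earlier steps, with
respect to $\kappa$. Then $\sum_j\ee K_j\le\beta^2n$. Since $\kappa\le1$ and
conditioning reduces entropy, $\gb{\log h}\le K_k+K_{k+L}$. Hence
$1/\gb{h^{\theta-1}}\le e^{K_k+K_{k+L}}$ is tight. Thus the $L^s(\mu)$ norm of
$d\tilde\mu/d\mu$ is tight for $s=(1-\theta/2)/(1-\theta)>1$, and the claim
follows from H\"older's inequality.

Fix a path $\gamma$, and add $te_{\gamma_j}$ to $\omega_j$ for each $j\in I$.
The logarithmic derivative at $t=0$ of the density of $\tilde\mu$ at $\gamma$
is $\beta LD$, where
\[
D:=1-\frac1L\sum_{j\in I}\bigl(e_{\gamma_j},\,
(1-\theta)M_j+\theta\tilde\mu(e_{\gamma_j})\bigr).
\]
Let $\chi$ be smooth and compactly supported, with $\chi=1$ near $\beta(1-q)$.
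Gaussian integration by parts gives
\[
\ee\tilde\mu(\xi\chi(\xi))=L^{-1}\ee\tilde\mu(\chi'(\xi))
+\beta\,\ee\tilde\mu(\chi(\xi)D).
\]
Since $|D|\le2$, we conclude that $\ee\tilde\mu(D)\to1-q$. But $\mu$ and
$\tilde\mu$ have the same conditional law given $(\gamma_k,\gamma_{k+L})$, so
$\tilde\mu(D)\le1-(1-\theta)\tilde\mu(A)$. Therefore $(1-\theta)q_*\le q$. Now
let $\theta\to0$.
\end{proof}

From here until the end of the proof of Theorem \ref{mainthm}, all estimates
are uniform over $\beta$ in a compact subset of $(\beta_c,\infty)$. The
following is the form of path localization that we need.

\begin{lmm}\label{meetlmm}
We have
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\frac1n\sum_k
\nu\biggl|\frac1L\sum_{j=k+1}^{k+L}R(\eta_j)-q\biggr|=0.
\]
\end{lmm}
\begin{proof}
Write $R(\eta_j)=(e_{\gamma_j},e_{\gamma_j'})$. Given $\omega$ and $\gamma'$,
the variables $(e_{\gamma_j}-M_j^r(\gamma),e_{\gamma_j'})$ are bounded, and are
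orthogonal when their indices differ by at least $2r$. So replacing
$e_{\gamma_j}$ by $M_j^r(\gamma)$ changes the window average by $O(\sqrt{r/L})$
in $L^2$. Replace $e_{\gamma_j'}$ by $M_j^r(\gamma')$ in the same way. The
result differs from the window average of $\alpha_j^r$ by at most that of
$|M_j^r(\gamma)-M_j^r(\gamma')|$, and
\[
\frac1n\sum_j\nu|M_j^r(\gamma)-M_j^r(\gamma')|^2\to2(\bar\alpha^r-q).
\]
By Lemma \ref{purelmm} and Dini's theorem, $\bar\alpha^r\to q$ uniformly. Lemma
\ref{llnlmm}, applied to $\alpha^r$ with $r$ large, finishes the proof.
\end{proof}

We now apply the Edwards--Sokal construction \cite{es88} to the labels of the
two replicas. Given everything else, \emph{cut} the bonds $(i,i+1)$,
$1\le i<n$, independently with probabilities
$\min\{1,e^{-\eta_i\cdot\eta_{i+1}}\}$. The cuts split $\{1,\ldots,n\}$ into
intervals $\mathcal C$, called clusters. We include the cuts in $\gb{\cdot}$
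and $\nu$. Put
\[
a_i:=\kappa(\gamma_{i+1}-\gamma_i)\kappa(\gamma_{i+1}'-\gamma_i'),\qquad
a_i':=\kappa(\gamma_{i+1}'-\gamma_i)\kappa(\gamma_{i+1}-\gamma_i').
\]
Then $a_i'=a_ie^{-\eta_i\cdot\eta_{i+1}}$. In the joint density, a cut bond
therefore has weight $\min\{a_i,a_i'\}$, and an uncut bond has weight
$(a_i-a_i')^+$. It follows that, for each $\omega$, \emph{the joint law is
invariant under exchanging $\gamma$ and $\gamma'$ on any set of clusters}. Such
an exchange reverses the sign of $\Delta(\mathcal C)$ on those clusters.

Given $\eta$, the cuts are independent of $V$. So if a set $A$ is determined by
the cuts, Lemma \ref{lclmm}(b) gives
\begin{equation}\label{clusterbd}
\nu(\Delta(A)^2\mid\eta,\text{cuts})\le4|A|,\qquad
\nu(\Delta(A)^4\mid\eta,\text{cuts})\le C|A|^2.
\end{equation}

\begin{lmm}\label{clusterlmm}
We have $\lim_{\ell\to\infty}\limsup_{n\to\infty}n^{-1}
\nu\bigl(\sum_{|\mathcal C|>\ell}|\mathcal C|\bigr)=0$.
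\end{lmm}
\begin{proof}
Let $R$ vanish outside the ball of radius $r_0$, and choose a window of length
$L$ uniformly at random. By Lemma \ref{meetlmm}, with probability close to one
it contains at least $qL/2$ times with $|\eta_j|\le r_0$. By \eqref{kin},
outside an event of probability $C/K^2$, it contains at most $qL/4$ times with
$|\eta_{j+1}-\eta_j|>K$. In that case, at least $qL/4-1$ of its bonds are cut
with probability at least $e^{-r_0(r_0+K)}$ each. Taking $K$ and then $L$
large, we see that the window contains a cut with probability close to one. A
cluster longer than $2L$ contains at least $|\mathcal C|/2$ windows without a
cut, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
For $I_k=(k,k+L]$, let $H_{I_k}:=\sum_{j\in I_k}\omega_j(\gamma_j)$, and define
\[
Q_n:=\frac1{2n}\sum_{\mathcal C}\Delta(\mathcal C)^2,\qquad
Q_k^L:=\frac1{2L}\sum_{\mathcal C}\Delta(\mathcal C\cap I_k)^2.
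\]
By the exchange symmetry, $\gb{Q_n}=v_n$ and $\gb{Q_k^L}=\var_\mu(H_{I_k})/L$.
We will show that $Q_n$ has a deterministic limit.

Fix an offset and divide time into windows of length $L$. A cluster contained
in one window contributes equally to $Q_n$ and to the sum of $LQ_k^L/n$ over
these windows. A cluster $\mathcal C$ is split for at most $|\mathcal C|$ of
the $L$ offsets. Averaging over the offset and using \eqref{clusterbd}, we get
\begin{equation}\label{step1}
\nu\biggl|Q_n-\frac1n\sum_kQ_k^L\biggr|\le
\frac Cn\,\nu\biggl(\sum_{\mathcal C}|\mathcal C|
\min\Bigl\{1,\frac{|\mathcal C|}L\Bigr\}\biggr)+\frac{CL}n.
\end{equation}
By Lemma \ref{clusterlmm}, this tends to zero as $n\to\infty$ and then
$L\to\infty$.

Now fix $L$. Let $\gamma_{\rm in}$ be the restriction of $\gamma$ to $I_k$, and
$\gamma_{\rm out}$ its restriction to the complement of $(k-r,k+L+r)$. Let
$b_k^r$ be the total variation distance, under $\mu$, between the law of
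$(\gamma_{\rm in},\gamma_{\rm out})$ and the product of its marginals. If both
gaps contain a cut, then exchanging the replicas on the clusters that meet
$I_k$ turns $(\gamma_{\rm in},\gamma_{\rm out})$ into
$(\gamma_{\rm in}',\gamma_{\rm out})$. So $b_k^r$ is at most the probability
that one of the gaps has no cut. By Lemma \ref{clusterlmm},
\begin{equation}\label{mix}
\lim_{r\to\infty}\limsup_{n\to\infty}\frac1n\sum_k\ee b_k^r=0.
\end{equation}

This has two consequences. First, if $|k-k'|\ge L+r$, the Gibbs covariance of
$\min\{Q_k^L,K\}$ and $\min\{Q_{k'}^L,K\}$ is at most $2K^2b_k^r$. Since
$\nu((Q_k^L)^2)\le C$ by \eqref{clusterbd}, the truncation can be removed, and
\begin{equation}\label{step2}
\lim_{n\to\infty}\nu\biggl|\frac1n\sum_k\bigl(Q_k^L-\gb{Q_k^L}\bigr)\biggr|=0.
\end{equation}
Second, if $F$ is a function of $\gamma_{\rm in}$ bounded by $K$, then
$\gb{|\gb{F\mid\gamma_{\rm out}}-\gb F|}\le2Kb_k^r$. All centered moments of
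$H_{I_k}$ are bounded, by Lemma \ref{lclmm}(a). Truncating once more, we find
that the local observable
\[
\phi_k^{L,r}:=L^{-1}\var_\mu(H_{I_k}\mid\gamma_{k-r},\gamma_{k+L+r})
\]
satisfies
\begin{equation}\label{step3}
\lim_{r\to\infty}\limsup_{n\to\infty}\frac1n\sum_k
\nu\bigl|\gb{Q_k^L}-\phi_k^{L,r}\bigr|=0.
\end{equation}
This observable has bounded second moments, so Lemma \ref{llnlmm} applies to it
after truncation.

Combining \eqref{step1}, \eqref{step2} and \eqref{step3}, we see that for each
$\ep>0$ there is a deterministic continuous function of $\beta$ that is within
$\ep$ of $Q_n$ in $L^1(\nu)$ for all large $n$, uniformly in $\beta$. Hence
$Q_n$ converges in $L^1(\nu)$, uniformly, to a deterministic continuous
function $v$. The same then holds for $v_n=\gb{Q_n}$, and
$p_n''=\ee v_n\to v$ uniformly. Therefore $p$ is twice continuously
differentiable with $p''=v$, and (i) is proved.

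Given the path at odd times, its positions at even times are independent, and
vice versa. Consequently
\[
v_n\ge\frac1{2n}\sum_k
\gb{\var_\mu(\omega_k(\gamma_k)\mid\gamma_{k-1},\gamma_{k+1})}.
\]
The conditional variance is a local observable that is almost surely positive.
So $v>0$ by Lemma \ref{llnlmm}.

It remains to prove (ii). By \eqref{clusterbd} and Lemma \ref{clusterlmm},
$\max_{\mathcal C}|\Delta(\mathcal C)|/\sqrt n\to0$ in probability: use fourth
moments for the clusters of length at most $\ell$, and second moments for the
others. The exchange symmetry and the convergence of $Q_n$ now give, for each
$t\in\rr$,
\[
\bigl|\gb{e^{itH_n/\sqrt n}}\bigr|^2=
\Bigl\langle\prod_{\mathcal C}\cos\frac{t\Delta(\mathcal C)}{\sqrt n}
\Bigr\rangle\to e^{-vt^2}\quad\text{in probability.}
\]
Every subsequence has a further subsequence along which, almost surely, this
holds for all rational $t$ and $v_n\to v$. The Gibbs laws of
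$(H_n-U_n)/\sqrt n$ are then tight. Any limit point has mean zero, and its
convolution with its reflection is Gaussian with variance $2v$. By Cram\'er's
theorem, which says that convolution factors of a Gaussian law are Gaussian,
the limit point is the centered Gaussian law with variance $v$. This proves
(ii).
\end{proof}

We turn to Theorem \ref{entthm}, with $\beta>\beta_c$ fixed and \eqref{spec} in
force. Let $f_k:=Z_{0,k}(0,\cdot)$ and $f_k^\circ:=\kappa*f_{k-1}$, so that
$f_k=e^{\beta\omega_k}f_k^\circ$. With $g_k$ as before,
$g_k=\kappa*(e^{\beta\omega_{k+1}}g_{k+1})$. Under $\mu$, the density of
$\gamma_k$ is $\mu_k=f_kg_k/Z_n$, and its law given $\gamma_{k+1}=y$ is
\[
P_y(dx):=\frac{f_k(x)\kappa(y-x)}{f_{k+1}^\circ(y)}\,dx.
\]
The $\sigma$-algebras
\[
\cg_k:=\sigma(f_k,\ldots,f_n)=\sigma(f_k,\omega_{k+1},\ldots,\omega_n)
\]
decrease in $k$, and $Z_n$ is $\cg_n$-measurable. So the variables
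$X_k:=\ee(U_n|\cg_{k-1})-\ee(U_n|\cg_{k+1})$ satisfy
\begin{equation}\label{mart}
\sum_{k=2}^{n-2}\ee X_k^2\le2\,\ee(\var(U_n\mid Z_n)).
\end{equation}
Let $D_k(x):=\gb{\sum_{j\le k}\omega_j(\gamma_j)\mid\gamma_k=x}$ and
$\bar D_k:=\ee(D_k|\cg_{k-1})$. Then $\bar D_k-\omega_k$ is determined by
$f_{k-1}$, and
\begin{equation}\label{xform}
X_k=\int\mu_{k+1}(y)\bigl(P_y(\bar D_k)+\omega_{k+1}(y)\bigr)\,dy
+(\text{a function of }f_{k+1},\ldots,f_n).
\end{equation}
Put $\Gamma_k:=\int\mu_{k+1}(y)\var_{P_y}(\bar D_k)\,dy$. If the path is
revealed backwards in time, the martingale increments of $H_n$ are
$D_k(\gamma_k)-P_{\gamma_{k+1}}(D_k)$. Since $\mu_{k+1}$ and $P_y$ are
$\cg_{k-1}$-measurable, Jensen's inequality gives
\begin{equation}\label{gammabd}
\sum_k\ee\Gamma_k\le np_n''\le n.
\end{equation}
Call $(\omega,x_0)$ \emph{$K$-regular at time $k$} if $\Gamma_k\le K$ and, in
coordinates centered at $x_0$, the following hold for all $y\in\rr^d$,
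$|x|\le1$ and $j\le J$:
\begin{equation}\label{reg}
\mu_k(x)\ge\frac1K,\qquad\frac{P_y(dx)}{dx}\le Ke^{-|y|^2/8},\qquad
\int|z|^jP_y(dz)\le K(1+|y|)^j.
\end{equation}

\begin{lmm}\label{reglmm}
Let $k$ be uniform on $[2,n-2]$. There is a constant $K$ such that, for all
large $n$, the pair $(\omega,\gamma_k)$ is $K$-regular at time $k$ with
probability at least $3/4$.
\end{lmm}
\begin{proof}
By \eqref{kin}, \eqref{ac} and \eqref{gammabd}, the following are tight:
$\Gamma_k$; the vectors
\[
u_{k+1},\qquad\nabla\log f_k^\circ(\gamma_k)=-\gb{u_k\mid\gamma_k},\qquad
\nabla\log g_{k+1}(\gamma_{k+1})=\gb{u_{k+2}\mid\gamma_{k+1}};
\]
and $\sup_x|V_j(x)|/(1+|x|)$ for $j=k,k+1$. Let $h$ be the density of
$(\gamma_k,\gamma_{k+1})$, evaluated at the sampled path. Then $1/h$ is also
tight. Indeed, $|\eta_k|$ is tight by Lemma \ref{meetlmm} and \eqref{kin}. So
for large $\rho$, with high probability $(\gamma_k,\gamma_{k+1})$ lies in
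\[
\{(x,y):\mu(|\gamma_k-x|\le\rho)\ge1/2,\ |y-x|\le\rho\}.
\]
This set has volume at most $C\rho^{2d}$, so the part of it where $h<s$ has
$\mu$-mass at most $Cs\rho^{2d}$.

Suppose that all these quantities are bounded by a constant, and move
$\gamma_k$ to the origin. Multiply the $f$'s and the $g$'s by constants so that
$f_k^\circ(0)=g_{k+1}(\gamma_{k+1})=1$. The bound on $1/h$ becomes
$\int f_kg_k\le C$. By \eqref{semi}, both $f_k$ and
$e^{\beta\omega_{k+1}}g_{k+1}$ are at least $ce^{-|x|^2/2-C|x|}$. Convolving
with $\kappa$ gives
\[
\min\{f_{k+1}^\circ(x),g_k(x)\}\ge ce^{-|x|^2/4-C|x|}\ge c'e^{-|x|^2/3}.
\]
This proves the first bound in \eqref{reg}, and shows that
$\int f_k(x)e^{-|x|^2/3}dx\le C$. The convex function
$e^{|x|^2/2}f_k^\circ(x)$ is bounded by its averages over balls, so $f_k\le C$
on the unit ball. The second bound follows. For the third, note that
$|z|^j\kappa(y-z)e^{|y|^2/3}\le Ce^{-|z|^2/3}$ when $|z|$ exceeds a large
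multiple of $1+|y|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entthm}]
Lemma \ref{lclmm}(a) gives $\var(U_n)\le n$, and \eqref{conc} gives
$\var(\log Z_n)\le\beta^2n$. Also $\var(S_n|Z_n)=\beta^2\var(U_n|Z_n)$. By
\eqref{mart}, it is therefore enough to show that $\sum_k\ee X_k^2\ge cn$.

Let $\chi_0:\rr^d\to[0,1/2]$ be a nonzero smooth function supported in the unit
ball. For $x_0\in\rr^d$ and $\ep<1$, put $\chi(x):=\chi_0((x-x_0)/\ep)$ and
$\tau(y):=P_y(\chi)$. Define two transformations $T^\pm$ of the environment by
\begin{align*}
\omega_k&\mapsto\omega_k+\varphi^\pm,&\varphi^\pm&:=\beta^{-1}\log(1\pm\chi),\\
\omega_{k+1}&\mapsto\omega_{k+1}-\psi^\pm,&\psi^\pm&:=\beta^{-1}\log(1\pm\tau).
\end{align*}
The first change multiplies $f_{k+1}^\circ$ by $1\pm\tau$, and the second
cancels this factor. So $T^\pm$ leaves $f_j$ unchanged for every $j\ne k$. It
replaces $P_y$ by $P_y^\pm=(1\pm\chi)P_y/(1\pm\tau(y))$, and thus changes
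$\mu_k$ by a factor between $1/3$ and $3$. By \eqref{xform},
\[
X_k\circ T^\pm-X_k=\int\mu_{k+1}(y)\biggl(
\pm\frac{\cov_{P_y}(\chi,\bar D_k)}{1\pm\tau(y)}
+\frac{\kl(P_y^\pm|P_y)}\beta\biggr)dy.
\]
Add these two identities, supposing that $(\omega,x_0)$ is $K$-regular. Then
$\tau\le C\ep^d$. The covariance terms cancel to leading order, and leave a
total of at most $C\ep^{3d/2}\sqrt{\Gamma_k}$ in absolute value. On the other
hand, $\kl(P_y^\pm|P_y)\ge c\var_{P_y}(\chi)$, and
\[
\int\mu_{k+1}(y)\var_{P_y}(\chi)\,dy=\int\mu_k\chi^2-\int\mu_{k+1}\tau^2
\ge c\ep^d-C\ep^{2d}.
\]
These constants do not depend on $\ep$. So we can fix $\ep$ and $c_1>0$ such
that, for all $K$-regular pairs,
\begin{equation}\label{second}
X_k\circ T^++X_k\circ T^--2X_k\ge c_1.
\end{equation}

We finally check that $T^\pm$ distorts $\pp$ by a bounded factor. By
\eqref{spec}, the Sobolev space $W^{J,2}(\rr^d)$ embeds continuously in $\ch$.
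The measures $P_y$ form an exponential family in $y$. Hence, in coordinates
centered at $x_0$, \eqref{reg} shows that the derivatives of $\tau$ of order at
most $J$ are bounded by $C(1+|y|)^Je^{-|y|^2/8}$. So $|\varphi^\pm|_\ch$ and
$|\psi^\pm|_\ch$ are bounded for regular pairs.

Take $x_0=\gamma_k$, and consider the four normalized Wiener integrals
\[
\omega_k(\varphi^\pm)/|\varphi^\pm|_\ch,\qquad
\omega_{k+1}(\psi^\pm)/|\psi^\pm|_\ch,
\]
where the latter is set to zero if $\psi^\pm\notin\ch$. Note that $\psi^\pm$
depends only on $x_0$ and $\omega_1,\ldots,\omega_k$. So under $\qq$, each
integral is standard normal or zero, given $\gamma$ and the earlier fields. By
\eqref{ent}, the sum over $k$ of their second moments under $\nu$ is at most
$Cn$. Let $A_k$ be the set of $K$-regular pairs $(\omega,x_0)$ for which the
four integrals are bounded by a large constant. By Lemma \ref{reglmm},
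\begin{equation}\label{many}
\sum_k\nu((\omega,\gamma_k)\in A_k)\ge n/2\quad\text{for large }n.
\end{equation}
For fixed $x_0$, apply the Cameron--Martin formula first in $\omega_{k+1}$ and
then in $\omega_k$. This gives $\ee(1_{A_k}\,F\circ T^\pm)\le C\,\ee F$ for
every $F\ge0$. Taking $F=\mu_k(x_0)X_k^2$ and integrating over $x_0$, we obtain
\[
\int\ee\bigl(1_{A_k}\,\mu_k(x_0)\,(X_k\circ T^\pm)^2\bigr)\,dx_0
\le3C\,\ee X_k^2.
\]
Together with \eqref{second}, this shows that
$c_1^2\,\nu((\omega,\gamma_k)\in A_k)\le C\,\ee X_k^2$. Summing over $k$ and
using \eqref{many} gives $\sum_k\ee X_k^2\ge cn$, as required.
\end{proof}

\end{document}
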